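\documentclass[12pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{\textsc{Q.E.D.}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\id}{\mathrm{id}}

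\begin{document}
\title{Perverse sheaves on aspherical projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a perverse sheaf with characteristic zero coefficients on an aspherical complex projective manifold has nonnegative Euler characteristic, as conjectured by Liu-Maxim-Wang. No assumption is made on the fundamental group.

The inequality follows from a vanishing theorem: on the universal cover, the $\ell^2$-cohomology of every perverse sheaf is concentrated in degree zero. We show that a class in another degree would contradict hard Lefschetz on a blow-up of an infinite covering of the square of the manifold.

As applications we obtain sign inequalities for singular subvarieties, and the integrality of the $\ell^2$-Betti numbers of all coverings pulled back from the universal cover by algebraic maps.
\end{abstract}

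\section{Introduction}
A well known conjecture of Hopf, Chern and Thurston predicts that a closed aspherical manifold $X$ of real dimension $2n$ satisfies $(-1)^n\chi(X)\geq 0$. The explanation proposed by Singer is that the $\ell^2$-Betti numbers of the universal cover should vanish outside the middle degree.

For K\"ahler manifolds this approach was carried out by Gromov \cite{gromov} in negative curvature, and by Cao-Xavier \cite{cao_xavier} and Jost-Zuo \cite{jost_zuo} in nonpositive curvature.

When $X$ is projective, $(-1)^n\chi(X)$ is the Euler characteristic of one particular perverse sheaf, namely $\C_X[n]$. Liu-Maxim-Wang \cite{lmw} conjectured that on an aspherical projective manifold \emph{every} perverse sheaf has nonnegative Euler characteristic. This is a statement about all subvarieties of $X$, however singular, and all local systems on their Zariski open subsets. In this paper we prove it for coefficients of characteristic zero.

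\subsection{Euler characteristics.}
\begin{theorem}\label{main}
Let $X$ be an aspherical complex projective manifold and $P$ a perverse sheaf on $X$ with coefficients in a field of characteristic zero. Then
\[\chi(X,P)\geq 0.\]
\end{theorem}
For abelian varieties this is due to Franecki-Kapranov \cite{fk}. Liu-Maxim-Wang proved it when the cotangent bundle is nef. Arapura-Wang \cite{aw} stated the conjecture for K\"ahler manifolds, and proved it in the projective case when $\pi_1(X)$ has a faithful semisimple rigid representation. The strongest earlier result known to us is that of Deng-Wang \cite{dw}, who treat projective manifolds whose fundamental group is large and has an almost faithful linear representation.

These proofs draw their positivity from a curvature condition or from a linear representation. Neither is available in Theorem \ref{main}, where $\pi_1(X)$ is not even assumed to be residually finite.

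\subsection{Vanishing.}
Let $X$ be a connected projective manifold and $\wt X\to X$ a Galois covering with group $\Gamma$.
\begin{definition}
The covering is \emph{polarised} if the first Chern class of some ample line bundle $L$ lies in the image of $H^2(\Gamma,\R)\to H^2(X,\R)$.
\end{definition}
The universal cover of an aspherical $X$ is polarised, since this map is then an isomorphism. We always take $L$ very ample and use the same letter for its class.

A constructible complex $A$ of $\C$-vector spaces on $X$ has $\ell^2$-Betti numbers $b_i(A)$ with respect to $\wt X$. Their alternating sum is $\chi(X,A)$. The definition is recalled in Section \ref{l2}.
\begin{theorem}[Vanishing]\label{vanishing}
If $\wt X\to X$ is polarised then every perverse sheaf $P$ of $\C$-vector spaces on $X$ satisfies
\[b_i(P)=0\quad\text{for } i\neq 0,\qquad b_0(P)=\chi(X,P).\]
\end{theorem}
The proof occupies Section \ref{proof}. Theorem \ref{main} follows, because a perverse sheaf is defined over a finitely generated field, and in characteristic zero such a field embeds in $\C$.

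For abelian varieties Theorem \ref{vanishing} is equivalent to the generic vanishing theorem of Kr\"amer-Weissauer \cite{kw} and Schnell \cite{schnell}. For $P=\C_X[n]$ it is the vanishing predicted by Singer. Consequences for singular subvarieties and for maps to $X$ are collected in Section \ref{examples}.
\begin{remark}
We use hyperplane sections and harmonic metrics. So we make no claim about non-projective K\"ahler manifolds, or about coefficients of positive characteristic.
\end{remark}

\subsection{Hard Lefschetz and the diagonal.}
We describe the method. Let $P$ be simple, of generic rank $r$, with support $Z$ of dimension $d$. Induction on $d$ leaves only $\beta=b_{\pm1}(P)$ to be dealt with.

Consider $M=(\wt X\times\wt X)/\Gamma$. The diagonal is a compact submanifold of $M$. Blow it up, with exceptional divisor $E$, and consider the classes
\[(1-b)L_1+bL_2-sE,\]
where $L_1,L_2$ are pulled back from the two factors. On the one hand, we show that hard Lefschetz for this class fails, for a perverse sheaf built from $P$, at a value
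\[b\sim\frac{\beta}{r\deg Z}\,s^d\qquad(s\to0).\]
On the other hand $L_1$ and $L_2$ are cohomologous on $M$, and we deduce that the class is K\"ahler for $s<1/2$, no matter how small $b>0$ is. This forces $\beta=0$. For $d=2$ and constant coefficients the obstruction is just the Hodge index inequality $b\deg Z\geq\beta s^2$, to leading order in $s$.

The main difficulty is that harmonic theory is only available on a resolution, where the classes above are no longer K\"ahler. We descend from the resolution by letting $b$ be complex and applying the maximum principle to the inverse of the Lefschetz operator.

We rely on Mochizuki's theory of tame harmonic bundles, in the form of Theorem \ref{mochizuki}. The hyperplane argument in Proposition \ref{lefschetz} is modelled on de Cataldo-Migliorini \cite{dcm}. Section \ref{kahler} combines the gluing technique of Demailly-P\u aun \cite{dp} with the abundance of $L^2$ holomorphic sections on an infinite covering, exploited by Gromov \cite{gromov}, Koll\'ar \cite{kollar} and Napier-Ramachandran \cite{nr}. In a different setting, the Hodge theory of the diagonal with unequal polarisations has been used to bound the rank of Calabi-Yau Hodge structures, see Hu-Liu-Shen \cite{hls} and the work of OpenAI cited there.

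\section{The $\ell^2$-cohomology of constructible complexes}\label{l2}
From now on complexes of sheaves are bounded and algebraically constructible, with coefficients in $\C$. We write $A^\vee$ for the Verdier dual. Intersection complexes $\IC(V)$ are normalised to be perverse. The constructions in this section are standard for coverings, see \cite{luck} and \cite{eyssidieux}, but we need slightly more generality.

\subsection{Definition.}
Let $B$ be a finite simplicial complex and $q:\wt B\to B$ a simplicial local homeomorphism. Let $A$ be a complex on $B$ whose cohomology sheaves are constant on open simplices. Taking derived sections over open stars,
\[\sigma\mapsto R\Gamma(\st\sigma,A),\]
gives a complex of representations of the face poset of $B$. It is quasi-isomorphic to a bounded complex $\sigma\mapsto A(\sigma)$ of finite dimensional projective representations, which is functorial in $A$ up to homotopy.

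The \v Cech complex of the cover of $\wt B$ by stars of vertices has one term $A(q\wt\sigma)$ for each simplex $\wt\sigma$ of $\wt B$. Its square summable cochains form a complex of Hilbert spaces.
\begin{definition}
$\cH^i(\wt B,A)$ is the reduced cohomology of this complex, that is the cocycles modulo the closure of the coboundaries.
\end{definition}
Up to equivalence of norms this is unchanged by subdivision. Morphisms in the derived category induce bounded operators. Whenever we call an operator invertible, its inverse is bounded.

For $\wt X\to X$ we write simply $\cH^i(A)$, and $b_i(A)$ is its von Neumann dimension. In this case the finitely supported cochains form a bounded complex $C(A)$ of finitely generated free $\C\Gamma$-modules. For any $\Gamma$-module $\mathbb V$, the complex $C(A)\otimes_{\C\Gamma}\mathbb V$ computes $H^*(X,A\otimes\mathbb V)$. Verdier duality identifies $C(A^\vee)$ with the $\C\Gamma$-dual of $C(A)$. So by \cite{luck} Chapter 1 the $b_i$ are subadditive in distinguished triangles, and
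\begin{equation}\label{basic}
\sum_i(-1)^ib_i(A)=\chi(X,A),\qquad b_i(A^\vee)=b_{-i}(A).
\end{equation}

\begin{lemma}\label{weak}
Let $P$ be perverse and $H\in|L|$. For $i<0$ the restriction $\cH^i(P)\to\cH^i(P|_H)$ is injective with closed image.
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of the affine variety $X\setminus H$. Artin vanishing holds for weakly constructible complexes (\cite{ks} Theorem 10.3.8), so $H^i_c(X\setminus H,P\otimes\mathbb V)=0$ for $i<0$ and every $\Gamma$-module $\mathbb V$. Hence $C(j_!j^*P)$ is homotopy equivalent to a complex $F$ of finitely generated projective modules in degrees $\geq0$.

Now $C(P)$ is equivalent to the cone of a map $C(P|_H)[-1]\to F$. In negative degrees this cone has the same $\ell^2$ cochains and coboundaries as $C(P|_H)$, and its cocycles form a closed subspace of those of $C(P|_H)$.
\end{proof}

\subsection{The product.}
Put $W=X\times X$ and $M=(\wt X\times\wt X)/\Gamma$, with covering map $p:M\to W$. The diagonal of $\wt X$ descends to a compact submanifold $\Delta\subset M$, mapped isomorphically onto the diagonal of $W$. We denote the latter by $\Delta$ too.

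The $\ell^2$ complex of $A\boxtimes A'$ on $M$ is $C(A)\otimes_{\C\Gamma}\ell^2\Gamma\otimes_{\C\Gamma}C(A')$. Its Laplacian is the sum of the commuting Laplacians of the factors. So there is a K\"unneth formula
\begin{equation}\label{kunneth}
\cH^k(M,A\boxtimes A')=\bigoplus_{i+i'=k}\cH^i(A)\otimes_\Gamma\cH^{i'}(A'),
\end{equation}
where the tensor product is that of Hilbert $\Gamma$-modules. It is functorial for bounded equivariant operators on each factor.

When $A'=A^\vee$, the identity of $A$ gives a class $[\Delta_A]\in H^0_\Delta(M,A\boxtimes A^\vee)$. Dually, a class in $\cH^0(M,A\boxtimes A^\vee)$ can be restricted to $\Delta$, contracted and integrated. On cochains these two operations are the unit and the trace for the duality between $C(A)$ and $C(A^\vee)$. This gives the Lefschetz formula
\begin{equation}\label{trace}
\int_\Delta(1\otimes\Pi)[\Delta_A]=\sum_i(-1)^i\tr_\Gamma\big(\Pi\,|\,\cH^i(A^\vee)\big)
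\end{equation}
for any bounded equivariant operator $\Pi$ of degree zero.

\subsection{Modifying one sheet.}
We will blow up $\Delta\subset M$ but not the other components of $p^{-1}(\Delta)$. The following device lets us do this with finitely many local models.

Choose a small closed regular neighbourhood $T$ of $\Delta$ in $W$ which is a subcomplex. Let $\cW$ be the non-Hausdorff manifold obtained by gluing two copies of $W$ along $W\setminus T$. We call them the \emph{special} and the \emph{ordinary} copy. Then $p$ lifts to a local biholomorphism $M\to\cW$. It sends the component of $p^{-1}(T)$ containing $\Delta$ to the special copy, and all other components to the ordinary copy. Inside $\cW$, the symbol $\Delta$ means the diagonal of the special copy. It is a closed subset.

The face poset of $\cW$ is that of $W$ with the simplices of $T$ doubled. So the definition of $\cH^*(M,A)$ applies unchanged to any complex $A$ on $\cW$ which is constructible on both copies. If $A$ is pulled back from $W$ we recover the previous groups. If $A$ is supported on $\Delta$ we get the finite dimensional groups $H^*(\Delta,A)$.

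By a \emph{manifold over $\cW$} we mean a space $\cN$ obtained from two projective manifolds over $W$, isomorphic over $W\setminus\Delta$, by gluing them over $W\setminus T$. A manifold over $X$ is just a projective manifold with a morphism to $X$. In both cases, writing $\nu:\cN\to B$ for the structure map, the fibre product $N=\cN\times_B\wt B$ is a Hausdorff manifold. For a complex $A$ on $\cN$ we put
\[\cH^*(N,A)=\cH^*(\wt B,R\nu_*A).\]
The main example is the blow-up $\pi:\wh\cW\to\cW$ along $\Delta$. Here $N$ is the blow-up $\wh M$ of $M$ along $\Delta$. We write $E$ for the exceptional divisor and $e=-[E]$.

\section{Hard Lefschetz theorems}\label{hl}
We recall the results on semisimple local systems that we need.
\begin{theorem}[Mochizuki]\label{mochizuki}
Let $Y$ be a projective manifold of dimension $k$ and $D$ a simple normal crossing divisor.
\begin{enumerate}
\item A semisimple local system $V$ on $Y\setminus D$ carries a tame pure imaginary pluriharmonic metric $h$. Such metrics are preserved by pullbacks, duals and tensor products. Their Higgs fields are bounded on logarithmic vector fields.
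\item For such a metric and a Poincar\'e type metric on $Y\setminus D$, the complex of sheaves on $Y$ of $V$-valued forms which are locally $L^2$, together with their differentials, is quasi-isomorphic to $\IC(V)[-k]$.
\item Let $g$ be a morphism of projective varieties, $A$ a semisimple perverse sheaf on its source and $\rho$ a relatively ample class. Then the $A_j={}^pH^j(Rg_*A)$ are semisimple, and $\rho^j:A_{-j}\to A_j$ is an isomorphism for $j\geq0$.
\end{enumerate}
\end{theorem}
Parts 1 and 3 are proved in \cite{mochizuki1}, building on work of Simpson, Jost-Zuo and Sabbah. Part 2 is the comparison theorem of \cite{mochizuki2} at the twistor parameter $\lambda=1$. For variations of Hodge structure it goes back to Cattani-Kaplan-Schmid \cite{cks} and Kashiwara-Kawai \cite{kk}.

Parts 2 and 3 also apply to manifolds over $\cW$, as they can be checked on each copy. By Deligne's criterion \cite{deligne}, which is valid for any $t$-structure, part 3 gives a decomposition
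\begin{equation}\label{decomposition}
Rg_*A\cong\bigoplus_jA_j[-j].
\end{equation}

\subsection{Rescaling.}
\begin{definition}
A complex cohomology class $\theta$ of degree two is \emph{Lefschetz} on $A$ if $\theta^i:\cH^{-i}(N,A)\to\cH^i(N,A)$ is invertible for all $i\geq0$.
\end{definition}
This property passes to direct summands. We use the same word for any bounded operator of degree two on a graded Hilbert space.

Let $g$ be a morphism of manifolds over $\cW$, with $A$ and $\rho$ as in part 3 above, and let $\theta$ be a class on the target. Use \eqref{decomposition} to split the cohomology of $A$. Let $S_t$ act by $t^{j/2}$ on the summand coming from $A_j$. Let $\rho_0$ be induced by the maps $\rho:A_j\to A_{j+2}$.
\begin{lemma}\label{rescale}
As $t\to0^+$, in operator norm,
\[S_t^{-1}(\theta+t\rho)S_t=\theta+\rho_0+O(t^{1/2}),\]
and the error term is independent of $\theta$. If $\theta$ is Lefschetz on every $A_j$ then $\theta+\rho_0$ is Lefschetz. In that case $\theta+t\rho$ is Lefschetz on $A$ for small $t>0$.
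\end{lemma}
\begin{proof}
The class $\theta$ preserves each summand. The component of $\rho$ from $A_j$ to $A_{j'}$ lies in $\operatorname{Ext}^{2+j-j'}(A_j,A_{j'})$, so it vanishes for $j'>j+2$. In $S_t^{-1}(t\rho)S_t$ it is multiplied by $t^{(2+j-j')/2}$. This proves the expansion.

Split $\bigoplus A_j$ into $\rho_0$-strings generated by its primitive summands. If $\theta$ is Lefschetz on these, their cohomology splits topologically into $\theta$-strings. So the total space is a finite sum of terms
\[\cH'\otimes\C[\theta]/(\theta^{a+1})\otimes\C[\rho_0]/(\rho_0^{a'+1}),\]
each centred in degree zero, with $\cH'$ a Hilbert space. The operator $\theta+\rho_0$ is Lefschetz on each term, since it is the raising operator of a tensor product of representations of $\mathfrak{sl}_2$. The last assertion holds because invertibility is an open condition.
\end{proof}

\subsection{Harmonic forms.}
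Let $\cN$ be a manifold of dimension $k$ over $X$ or $\cW$. Let $D\subset\cN$ be a simple normal crossing divisor and $(V,h)$ a tame pure imaginary harmonic bundle on its complement. We pull all of these back to $N$. Boundedness on $N$ refers to metrics pulled back from $\cN$. The next statement is a variant of Dodziuk's theorem \cite{dodziuk}.
\begin{proposition}\label{derham}
$\cH^i(N,\IC(V))$ is topologically isomorphic to the reduced $L^2$ de Rham cohomology of $N\setminus D$ with values in $V$, in degree $k+i$, for a Poincar\'e type metric. Wedge product with a smooth closed form on $\cN$ corresponds to cup product with its class.
\end{proposition}
\begin{proof}
Let $F(\sigma)$ be the Fr\'echet complex of sections over $\nu^{-1}(\st\sigma)$ of the complex in Theorem \ref{mochizuki}, part 2. Those sheaves are fine. So for $A=R\nu_*\IC(V)[-k]$ there is a quasi-isomorphism $A(\sigma)\to F(\sigma)$ of complexes of poset representations.

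Form the \v Cech complex of $F$ on $\wt B$, using cochains which are square summable for every continuous seminorm. It receives continuous maps from the $\ell^2$ complex of $A$ and from the global $L^2$ de Rham complex. We claim both are quasi-isomorphisms.

For the second map use a partition of unity pulled back from $X$ or $W$. For the first, note that the cones of $A(\sigma)\to F(\sigma)$ are finitely many exact complexes of Fr\'echet spaces. By the open mapping theorem a cocycle in one of them has a primitive with any given seminorm under control. For a square summable sequence of cocycles, let the chosen seminorm increase sufficiently slowly along the sequence. This gives a square summable sequence of primitives, and proves the claim.

A continuous quasi-isomorphism of Fr\'echet complexes induces homeomorphisms on cohomology, again by the open mapping theorem. Hence it does so on reduced cohomology. Finally, wedge product with a closed form lifts up to homotopy to the projective complex $A(\sigma)$, where it represents the cup product.
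\end{proof}

Suppose the Poincar\'e type metric is given by a K\"ahler form $\Omega$. It is complete, so reduced cohomology is represented by $L^2$ harmonic forms. Write $\nabla$ for the flat connection of $V$, and $\nabla^c=i(D''-D')$ in the notation of Simpson \cite{simpson}. By the K\"ahler identities proved there, $\nabla$ and $\nabla^c$ have the same Laplacian, and it commutes with $\Omega\wedge$ and its adjoint. In particular $\Omega:\cH^{-1}\to\cH^1$ is invertible, and its inverse has norm at most $1$.

\begin{definition}
A class on $\cN$ is \emph{K\"ahler on $N$} if it has a real $(1,1)$ representative $\alpha$ such that $\Omega_0=\alpha+dd^c\phi$ is uniformly positive on $N$, for some smooth function $\phi$ on $N$ with bounded first and second derivatives.
\end{definition}
\begin{corollary}\label{complex_hl}
There is $c=c(k)\in(0,1)$ with the following property. Let $\Theta$ be K\"ahler on $N$, with $\Omega_0$ as above. Let $\gamma$ be a closed real $(1,1)$-form on $\cN$ with $-\Omega_0\leq\gamma\leq\Omega_0$. Then
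\[\Theta+w[\gamma]:\cH^{-1}(N,\IC(V))\to\cH^1(N,\IC(V))\]
is invertible for all $w\in\C$ with $|w|\leq c$.
\end{corollary}
\begin{proof}
Let $\sigma_i$ be defining sections of the components of $D$ on $\cN$, with $|\sigma_i|<1$. For small $\kappa>0$ the form
\[\Omega=\Omega_0-\kappa\sum_i dd^c\log(-\log|\sigma_i|^2)\]
is K\"ahler of Poincar\'e type, and $\Omega\geq\frac12\Omega_0$. The difference $\Omega-\alpha$ is bounded and is the differential of a bounded form, so it acts by zero on $L^2$ cohomology. Thus $\Theta$ acts as $\Omega$, and its inverse has norm at most $1$. Since $-2\Omega\leq\gamma\leq2\Omega$, the norm of $\gamma\wedge$ is bounded in terms of $k$ alone.
\end{proof}

\section{K\"ahler classes on the blow-up of the diagonal}\label{kahler}
In the rest of the paper the covering is polarised. The two projections $M\to X$ pull back $\wt X$ to the same principal $\Gamma$-bundle, namely $\wt X\times\wt X\to M$. So their compositions with $X\to B\Gamma$ are homotopic, and
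\begin{equation}\label{equal}
L_1=L_2\quad\text{in }H^2(M,\R).
\end{equation}
We have no control on a primitive of the difference, so this does not say that $L_1$ and $L_2$ act in the same way on $\ell^2$-cohomology. We will only use it on compact subvarieties. Fix a K\"ahler form $\omega\in L$, with pullbacks $\omega_1,\omega_2$.
\begin{proposition}\label{positivity}
If $a,b,s$ are positive rational numbers with $2s<a+b$, then $aL_1+bL_2-sE$ is K\"ahler on $\wh M$.
\end{proposition}
\begin{proof}
Put $A=aL_1+bL_2$ and $\omega_A=a\omega_1+b\omega_2$. Give $\mathcal O(E)$ a metric for which the canonical section $\sigma_E$ has norm $1$ outside a small neighbourhood of $E$. Let $\vartheta$ be its curvature and put $\alpha=\omega_A-s\vartheta$.

Take $l$ large and divisible. Let $F=\sum|\sigma_i|^2$, summed over an orthonormal basis of the $L^2$ holomorphic sections of $lA$ on $M$. As $M$ covers a compact manifold, H\"ormander's estimate bounds $F$ below by a positive constant. Cauchy's estimates bound $F$ and its derivatives above.

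Fix an integer $l'>2ls$. The sections vanishing to order $l'$ along $\Delta$ form a closed subspace of \emph{finite codimension}, because $\Delta$ is compact. Let $F'$ be the corresponding sum for this subspace. Then $F-F'$ is a finite sum of squared norms of $L^2$ holomorphic sections, so it tends to zero at infinity. Hence $\Sigma=\{F'=0\}$ is a compact analytic set containing $\Delta$, and $\log F'$ has bounded derivatives outside any neighbourhood of $\Sigma$. On $\wh M$ put
\[\psi=\frac1{2l}\log F'-s\log|\sigma_E|^2.\]
This tends to $-\infty$ along $\wh\Sigma=\pi^{-1}(\Sigma)$. Outside $\wh\Sigma$ it is smooth, and
\[\alpha+dd^c\psi=\tfrac12\omega_A+\tfrac1{2l}(l\omega_A+dd^c\log F')\geq\tfrac12\omega_A.\]

Next we show that $A-sE$ is ample on $\wh\Sigma$. Since $p|_\Sigma$ is finite, $L_1+L_2-tE$ is ample on $\wh\Sigma$ for small $t>0$. Since $L$ is very ample, the ideal of the diagonal in $W$ is generated by sections of $L_1+L_2$. So $L_1+L_2-E$ is generated by sections on $\wh M$ away from the other components of $p^{-1}(\Delta)$. On those components it agrees with $L_1+L_2$. Therefore it is nef on $\wh\Sigma$, and $L_1+L_2-tE$ is ample there for all $0<t<1$. By \eqref{equal}, $A-sE$ is numerically equivalent on $\wh\Sigma$ to $\frac{a+b}2(L_1+L_2)-sE$. This proves ampleness.

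An ample class on a compact analytic subset contains a K\"ahler form on a neighbourhood of it (see \cite{dp} Section 3). So there is a smooth function $\phi'$ near $\wh\Sigma$ with $\alpha+dd^c\phi'>0$. On a smaller relatively compact neighbourhood let $\phi$ be the regularised maximum of $\psi$ and $\phi'-C$. For large $C$ it equals $\psi$ near the boundary, so it extends by $\psi$ to all of $\wh M$. It equals $\phi'-C$ near $\wh\Sigma$. Thus $\alpha+dd^c\phi$ has the required properties.
\end{proof}

\section{Proof of the vanishing theorem}\label{proof}
We argue by induction on the dimension $d$ of the support of $P$. By subadditivity we may assume that $P$ is simple. Then $P=\IC(V)$ for an irreducible local system $V$, of rank $r$, on a smooth Zariski open subset $U$ of an irreducible subvariety $Z$. By \eqref{basic} it is enough to treat negative degrees. The case $d=0$ is trivial.

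If $d=1$ only the degree $-1$ can occur, and $H^{-1}(X,P\otimes\ell^2\Gamma)$ is the space of $\pi_1(U)$-equivariant maps $V^*\to\ell^2\Gamma$. The image of $\pi_1(U)$ in $\Gamma$ is infinite, since otherwise $L$ would have degree zero on $Z$. An infinite subgroup preserves no nonzero finite dimensional subspace of $\ell^2\Gamma$, because matrix coefficients vanish at infinity. So $b_{-1}(P)=0$.

Suppose from now on that $d\geq2$, and put $m=d-1$. Let $f:Y\to Z$ be a resolution which is an isomorphism over $U$, with $D=Y\setminus U$ a simple normal crossing divisor. Then
\[K=Rf_*\IC_Y(V)\cong\bigoplus_jK_j[-j].\]
The sheaf $P$ is a summand of $K_0$, and all other simple summands have smaller support.

Let $H\in|L|$ be general. Then $Y_H=f^{-1}(H)$ is smooth and transverse to $D$, and $\pi_1(U\cap H)\to\pi_1(U)$ is onto. So $P_H=P|_H[-1]$ is a simple perverse sheaf supported on $Z_H=Z\cap H$. Also
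\[K_H=Rf_*\IC_{Y_H}(V)=K|_H[-1]\cong\bigoplus_jK_{H,j}[-j].\]
By induction the $\ell^2$-cohomology of each $K_{H,j}$ is concentrated in degree zero. All of this applies equally to $V^*$ and $P^\vee$.

\subsection{Reduction to degree one.}
\begin{proposition}\label{lefschetz}
$\cH^i(P)=0$ for $|i|\geq2$, and $L:\cH^{-1}(P)\to\cH^1(P)$ is invertible.
\end{proposition}
\begin{proof}
The first assertion follows from Lemma \ref{weak}, induction and duality. Lemma \ref{weak} also gives $\|u\|\leq C\|u|_H\|$ for $u\in\cH^{-1}(P)$. We will prove
\begin{equation}\label{restriction}
\|u|_H\|^2\leq C\,\|Lu\|\,\|u\|.
\end{equation}
This shows that $L$ is injective with closed image, for both $P$ and $P^\vee$. Then
\[b_{-1}(P)\leq b_1(P)=b_{-1}(P^\vee)\leq b_1(P^\vee)=b_{-1}(P).\]
So the image has full dimension and $L$ is onto.

Let $\eta$ be an ample class on $Y$. The class $u|_H\in\cH^0(K_H)$ is killed by $\eta$. Indeed $\cH^2(K_H)=\cH^0(K_{H,2})$, and the component of $\eta$ mapping $P_H$ to $K_{H,2}$ vanishes because $K_{H,2}$ is semisimple with smaller support.

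Represent $u$ by a harmonic $m$-form on the covering of $U$, for a Poincar\'e type K\"ahler metric in the class $\eta$. For a $V$-valued form $v$ put $v^\dagger=h(\cdot,Jv)$, where $J$ multiplies $(p,q)$-forms by $i^{p-q}$. This is a $V^*$-valued form, and $\dagger$ intertwines $\nabla^c$ with the dual flat connection. In particular $u^\dagger$ is closed.

Let $H_t$ vary in a small ball $S\subset|L|$ around $H$. The family of pairs $(Y_{H_t},D\cap Y_{H_t})$ is trivialised by flows of smooth vector fields tangent to the boundary divisor. These distort Poincar\'e type metrics by a bounded amount. By Theorem \ref{mochizuki}, part 1, the same is true for $h$. So $u$ pulls back to a closed $L^2$ form on the product of $S$ with the covering of $U\cap H$. By Fubini's theorem and the Poincar\'e lemma in $S$, for almost every $t$ the restriction $u_t$ to the slice is a closed $L^2$ form representing $u|_H$.

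Let $v_t$ be its harmonic part. It is primitive, since $\eta$ kills its class. As $u_t$ is closed for both $\nabla$ and $\nabla^c$, the difference $u_t-v_t$ lies in the closure of the image of each. Hence
\[\int u_t\wedge u_t^\dagger=\int v_t\wedge v_t^\dagger=\pm\|v_t\|^2,\]
with a sign depending only on $m$.

Now average over $t$ against a smooth probability measure with compact support in $S$. The average of the currents $[H_t]$ is a smooth closed form $\lambda\in L$. We obtain
\[\|u|_H\|^2\leq C\,\Big|\int\lambda\wedge u\wedge u^\dagger\Big|.\]
Since $u^\dagger$ is closed, only the harmonic part of $\lambda\wedge u$ contributes. This gives \eqref{restriction}.
\end{proof}

It remains to show that $\beta=b_{-1}(P)=b_1(P)$ is zero. Consider the simple perverse sheaf
\[Q=P_H\boxtimes P^\vee\]
on $W$, supported on $Z_H\times Z$, and pull it back to $\cW$. Let $\wh Q$ be its intermediate extension from $\cW\setminus\Delta$ to $\wh\cW$. For $b\in\C$ and $s>0$ put
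\[\ell_b=(1-b)L_1+bL_2,\qquad\theta_{b,s}=\ell_b+se.\]
We study the operator
\begin{equation}\label{operator}
\theta_{b,s}:\cH^{-1}(\wh M,\wh Q)\to\cH^1(\wh M,\wh Q).
\end{equation}

\subsection{Construction of a kernel.}
\begin{proposition}\label{kernel}
Suppose $\beta>0$. For small $s>0$ there is a complex number
\[b(s)=\frac{\beta}{r\deg Z}\,s^d\,(1+o(1))\]
such that \eqref{operator} is not injective at $b=b(s)$. Here $\deg Z=L^d\cdot Z$.
\end{proposition}
\begin{proof}
By \eqref{decomposition},
\[R\pi_*\wh Q=Q\oplus\cE,\qquad\cE=\bigoplus_j\cE_j[-j],\]
where the $\cE_j$ are semisimple perverse sheaves supported on $Z_H\subset\Delta$. On $H^*(\cE)$ the class $\ell_b$ acts as $L$. By \eqref{kunneth},
\[\cH^{\pm1}(M,Q)=\cH^0(P_H)\otimes_\Gamma\cH^{\pm1}(P^\vee).\]
Here $L_1$ acts as zero, and $L_2$ is invertible by Proposition \ref{lefschetz}.

\emph{The action of $e$.} Since $e$ is supported on $E$, it acts by restricting to $\Delta$, applying a map
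\[H^{-1}(\Delta,Q|_\Delta)\oplus H^{-1}(\cE)\longrightarrow H^1_\Delta(Q)\oplus H^1(\cE),\]
and forgetting supports. The space $H^1_\Delta(Q)=\Hom(P,P|_H)=\End(P_H)$ is one dimensional. By the same argument for $Q^\vee$ and duality, so is $H^{-1}(\Delta,Q|_\Delta)$.

Choose a general point $x\in Z_H\subset\Delta$. Near $x$ the variety $Z_H\times Z$ is smooth and meets $\Delta$ in a submanifold of codimension $d$. There $Q$ is a shifted local system, whose restriction to this submanifold is $\End V$. Let $\xi$ be the generator of $H^1_\Delta(Q)$ which near $x$ is the Thom class tensored with $\id$. Taking the trace and integrating over $Z_H$ identifies $H^{-1}(\Delta,Q|_\Delta)$ with $\C$. The element $1$ is then represented by the class $[x]\otimes\id/r$, supported at $x$. Write
\[\tau:\cH^{-1}(M,Q)\to\C\]
for restriction followed by this identification.

In a small ball around $x$ the blow-up formula gives
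\begin{equation}\label{local}
\cE=\bigoplus_{a=1}^{m}e^a\cdot\End V\,[2d-1-2a],\qquad e^d\cdot\id=-\xi.
\end{equation}
The term with $e^a$ belongs to $\cE_{2a-d}$. On the ball there are no morphisms between distinct terms of this sum, nor between these terms and $Q$. So the global decomposition restricts to the standard one.

It follows that $e$ sends $[x]\otimes\id/r$ to the class
\[v=e\cdot[x]\otimes\id/r\in H^m(\cE_{2-d}),\]
with no component along $\xi$. For $\sigma\in H^{-1}(\cE)$ write
\[e\sigma=\varphi(\sigma)\xi+e'\sigma,\qquad e'\sigma\in H^1(\cE).\]
The number $\varphi(\sigma)$ can be computed on the ball, where $\xi\neq0$. By \eqref{local}, $\varphi$ vanishes on all summands $H^{-1-j}(\cE_j)$ except $H^{-m}(\cE_{d-2})$. On that summand, a class which restricts to $e^m\cdot\id$ has $\varphi=-1$.

In this notation \eqref{operator} is
\begin{equation}\label{matrix}
(\zeta,\sigma)\longmapsto\big(bL_2\zeta+s\varphi(\sigma)\xi,\ \ s\tau(\zeta)v+(L+se')\sigma\big).
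\end{equation}

\emph{The exceptional part.} The maps $e_0:\cE_j\to\cE_{j+2}$ satisfy relative hard Lefschetz and preserve the decomposition by supports. The class $L$ is Lefschetz on each $\cE_j$, by Theorem \ref{mochizuki}, part 3, applied to the map from $\Delta$ to a point. So the proof of Lemma \ref{rescale} shows that $L+se':H^{-1}(\cE)\to H^1(\cE)$ is invertible for small $s$. Since $v$ lies in the summand $j=2-d$ and $\varphi$ only sees $j=d-2$, it also gives
\[\kappa(s):=\varphi\big((L+se')^{-1}v\big)=s^{d-2}\Big(\varphi\big((L+e_0)^{-1}v\big)+o(1)\Big).\]
The summand of $\cE_{2-d}$ with support $Z_H$ is $\IC(\End V)$. Let $\mathbf 1\in H^{-m}(\cE_{2-d})$ be its identity section, which is $e\cdot\id$ near $x$. Then $L^m\mathbf 1=(r\deg Z)\,v$. Also $e_0^m\mathbf 1=0$, because $\cE_d$ vanishes near $x$. Therefore
\[(L+e_0)^{-1}v=\frac1{r\deg Z}\sum_{a=0}^{m-1}(-1)^aL^{m-1-a}e_0^a\mathbf 1.\]
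Only the last term contributes to $\varphi$, and $\varphi(e_0^{m-1}\mathbf 1)=-1$. Thus
\begin{equation}\label{kappa}
\kappa(s)=\frac{(-1)^m}{r\deg Z}\,s^{d-2}(1+o(1)).
\end{equation}

\emph{The infinite dimensional part.} Put $\zeta=L_2^{-1}\xi\in\cH^{-1}(M,Q)$. We claim that
\begin{equation}\label{tau}
\tau(\zeta)=(-1)^m\beta.
\end{equation}
Let $A=P_H[-m]$. Generically $A$ is $V$ in degree zero and $A^\vee$ is $V^*[2m]$, so $[\Delta_A]$ is the Thom class tensored with $\id$. Write $\iota^*$ and $\iota_*$ for the restriction and Gysin maps of $H\subset X$ on the second factor. Then $\xi=(1\otimes\iota_*)[\Delta_A]$ and $\iota_*\iota^*=L$. So the restriction of $\zeta$ to the preimage of $H\times H$ is $(1\otimes\Pi)[\Delta_A]$, with
\[\Pi=\iota^*L^{-1}\iota_*,\qquad\tr_\Gamma\Pi=\tr_\Gamma(L^{-1}\iota_*\iota^*)=b_{-1}(P^\vee)=\beta.\]
The cohomology of $A^\vee$ lies in degree $-m$, so \eqref{trace} gives \eqref{tau}. In particular $\zeta\neq0$.

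Finally take $\sigma=-s\tau(\zeta)(L+se')^{-1}v$. By \eqref{matrix} the image of $(\zeta,\sigma)$ is
\[\big((b-s^2\tau(\zeta)\kappa(s))\,\xi,\ 0\big).\]
It vanishes for $b(s)=s^2\tau(\zeta)\kappa(s)$. By \eqref{kappa} and \eqref{tau} this has the stated form.
\end{proof}

\subsection{Descent from a resolution.}
\begin{proposition}\label{no_kernel}
There are $c',s_0>0$ such that \eqref{operator} is injective whenever $s\in(0,s_0)$ is rational and $|b-b_1|<c'b_1$ for some rational $b_1\in(0,\frac12)$.
\end{proposition}
\begin{proof}
By blow-ups with smooth centres lying over $\Delta$, modify $Y_H\times Y$ so that it maps to the blow-up of $W$ and the preimage of its boundary divisor has simple normal crossings. Use the result as the special copy, and $Y_H\times Y$ itself as the ordinary copy. This gives a manifold $\cN$ over $\cW$, of dimension $2d-1$, with a morphism $g:\cN\to\wh\cW$.

Start with an integral K\"ahler form on $Y_H\times Y$. Subtract small rational multiples of curvature forms of the exceptional divisors, supported over the interior of $T$. This produces a rational K\"ahler form $\rho$ on $\cN$.

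Let $I$ be the intersection complex on $\cN$ of the pullback of $V\boxtimes V^*$, and write
\[Rg_*I\cong\bigoplus_jG_j[-j].\]
Then $\wh Q$ is a summand of $G_0$, and everything else has support of dimension less than $2d-1$. Hence
\begin{equation}\label{primitive}
\rho_0=0\quad\text{on }\cH^*(\wh M,\wh Q).
\end{equation}

\emph{Step 1. For each small $s$, the class $\theta_{b,s}$ is Lefschetz on all the $G_j$ when $b$ is outside a closed discrete subset of $\C\setminus\{0\}$.}

Decompose $R\pi_*G_j=A_j\oplus\cE'_j$. Here $\cE'_j$ is a sum of shifted semisimple perverse sheaves on $\Delta$, and $A_j$ is an intermediate extension from $\cW\setminus\Delta$. On that open set $A_j$ agrees with the pullback of the semisimple sheaf ${}^pH^j(K_H\boxtimes K^\vee)$. So it is a direct summand of that pullback on all of $\cW$.

Apply \eqref{kunneth}, the induction hypothesis and Proposition \ref{lefschetz}. We find that $\cH^i(M,A_j)=0$ for $|i|\geq2$, that $L_1$ acts on $\cH^*(M,A_j)$ as zero, and that $L_2$ is Lefschetz on $A_j$. So $\ell_b$ is Lefschetz on $A_j$ for $b\neq0$. It is also Lefschetz on the perverse cohomology sheaves of $\cE'_j$, by hard Lefschetz on the compact manifold $\Delta$. By Lemma \ref{rescale} for $\pi$ there is $s_0\in(0,\frac14)$ such that $\theta_{1/2,s}$ is Lefschetz on all $G_j$ for $0<s<s_0$.

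Fix such an $s$. The operators
\[\theta_{b,s}^i:\cH^{-i}(\wh M,G_j)\to\cH^i(\wh M,G_j)\]
depend polynomially on $b$. For $i\geq2$ they act between finite dimensional spaces. For $i=1$ and $b\neq0$ they are Fredholm, because $e$ has finite rank and $H^*(\cE'_j)$ is finite dimensional. They are invertible at $b=\frac12$. Step 1 now follows from the analytic Fredholm theorem.

\emph{Step 2. Let $c=c(2d-1)$ be the constant of Corollary \ref{complex_hl}, and let $s$ and $b_1$ be as in the statement. For all $\eps>0$ and $|b-b_1|\leq cb_1/2$, the operator $\theta_{b,s}+\eps\rho:\cH^{-1}(N,I)\to\cH^1(N,I)$ is invertible.}

Write
\[\theta_{b_1,s}=\tfrac{b_1}2(L_1+L_2)+\Big((1-\tfrac32b_1)L_1+\tfrac{b_1}2L_2-sE\Big).\]
Since $2s<1-b_1$, the second term is K\"ahler on $\wh M$ by Proposition \ref{positivity}. So $\theta_{b_1,s}+\eps\rho$ is K\"ahler on $N$, with a form $\Omega_0\geq\frac{b_1}2(\omega_1+\omega_2)$. Apply Corollary \ref{complex_hl} with $\gamma=\frac{b_1}2(\omega_2-\omega_1)$.

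\emph{Step 3. The limit $\eps\to0$.}

Put $c'=c/4$. By Step 1 we can choose a closed disc centred at $b_1$, with radius between $c'b_1$ and $2c'b_1$, such that $\theta_{b,s}$ is Lefschetz on all $G_j$ for every $b$ on its boundary. Apply Lemma \ref{rescale} for $g$ to the operators
\[R_\eps(b)=S_\eps^{-1}(\theta_{b,s}+\eps\rho)S_\eps:\cH^{-1}(N,I)\to\cH^1(N,I).\]
They converge in norm to $R_0(b)=\theta_{b,s}+\rho_0$, uniformly in $b$, and $R_0(b)$ is invertible on the boundary circle. So on that circle $\|R_\eps(b)^{-1}\|\leq C$ for all small $\eps$, with $C$ independent of $\eps$.

By Step 2, $R_\eps(b)^{-1}$ is holomorphic on the whole disc. By the maximum principle the same bound holds in the interior. Letting $\eps\to0$ we get $\|y\|\leq C\|R_0(b)y\|$ for all $y$ and all $b$ in the disc. By \eqref{primitive}, the restriction of $R_0(b)$ to $\cH^{-1}(\wh M,\wh Q)$ is the operator \eqref{operator}. So that operator is injective.
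\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Suppose $\beta>0$. As $s\to0$ the number $b(s)$ of Proposition \ref{kernel} is nonzero and tends to zero, and so does its argument. So for small rational $s$ there is a rational $b_1\in(0,\frac12)$ with $|b(s)-b_1|<c'b_1$. Then Propositions \ref{kernel} and \ref{no_kernel} contradict each other. Hence $\beta=0$, which completes the induction. The formula for $b_0(P)$ follows from \eqref{basic}.
\end{proof}

\section{Examples}\label{examples}
Throughout this section $X$ is a projective manifold of dimension $n$ with a polarised covering, for instance an aspherical one.

\subsection{Singular subvarieties.}
The first inequality below is one of the singular versions of the Singer-Hopf conjecture proposed by Maxim \cite{maxim}.
\begin{corollary}\label{subvarieties}
Let $Z\subset X$ be a closed subvariety of pure dimension $d$. Then
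\[(-1)^d\sum_i(-1)^i\dim IH^i(Z)\geq0.\]
If $Z$ is a local complete intersection then also $(-1)^d\chi(Z)\geq0$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{vanishing} to $\IC_Z$. In the second case apply it to $\C_Z[d]$, which is then perverse.
\end{proof}
In particular, for any effective divisor $D\subset X$,
\[(-1)^n\chi(X\setminus D)\geq(-1)^n\chi(X)\geq0.\]
The corollary also bounds singularities. Suppose $D$ has isolated singular points, with Milnor numbers $\mu_x$, and is linearly equivalent to a smooth divisor $D'$. Then $\chi(D)=\chi(D')+(-1)^n\sum\mu_x$, and so
\[\sum_x\mu_x\leq(-1)^{n-1}\chi(D').\]

\subsection{Varieties mapping to $X$.}
Theorem \ref{vanishing} determines the $\ell^2$-Betti numbers of every constructible complex.
\begin{corollary}\label{complexes}
For any constructible complex $A$ on $X$,
\[b_j(A)=\chi(X,{}^pH^jA).\]
In particular, for any morphism $f:Y\to X$ from an algebraic variety, the $\ell^2$-Betti numbers of the induced $\Gamma$-covering of $Y$ are integers.
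\end{corollary}
\begin{proof}
By subadditivity, ${}^p\tau_{<j}A$ has $b_i=0$ for $i\geq j$, and ${}^p\tau_{>j}A$ has $b_i=0$ for $i\leq j$. The truncation triangles then give $b_j(A)=b_0({}^pH^jA)$. For the last assertion take $A=Rf_*\C_Y$.
\end{proof}
Here $Y$ may be singular or open. The formula also shows that these numbers do not depend on which polarised covering of $X$ is used.

If $Y$ is a projective manifold of dimension $k$ and $f$ is semismall, then $Rf_*\C_Y[k]$ is perverse. So the $\ell^2$-Betti numbers of the covering of $Y$ vanish outside degree $k$, and $(-1)^k\chi(Y)\geq0$. This holds even though $Y$ may contain rational curves.

\begin{thebibliography}{99}
\bibitem{aw} D. Arapura and B. Wang, \emph{Perverse sheaves on varieties with large fundamental groups}, arXiv:2109.07887.
\bibitem{cao_xavier} J. Cao and F. Xavier, \emph{K\"ahler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature}, Math. Ann. 319 (2001).
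\bibitem{cks} E. Cattani, A. Kaplan and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).
\bibitem{dcm} M. A. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem{deligne} P. Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, in Motives, Proc. Sympos. Pure Math. 55 (1994).
\bibitem{dp} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{dw} Y. Deng and B. Wang, \emph{Linear Chern-Hopf-Thurston conjecture}, arXiv:2405.12012.
\bibitem{dodziuk} J. Dodziuk, \emph{De Rham-Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977).
\bibitem{eyssidieux} P. Eyssidieux, \emph{Towards a $L^2$ cohomology theory for Hodge modules on infinite coverings}, preprint (2022).
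\bibitem{fk} J. Franecki and M. Kapranov, \emph{The Gauss map and a noncompact Riemann-Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000).
\bibitem{gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).
\bibitem{hls} Z. Hu, K. Liu and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.
\bibitem{jost_zuo} J. Jost and K. Zuo, \emph{Vanishing theorems for $L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and applications in algebraic geometry}, Comm. Anal. Geom. 8 (2000).
\bibitem{kk} M. Kashiwara and T. Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. RIMS 23 (1987).
\bibitem{ks} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{kollar} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.
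\bibitem{kw} T. Kr\"amer and R. Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).
\bibitem{lmw} Y. Liu, L. Maxim and B. Wang, \emph{Aspherical manifolds, Mellin transformation and a question of Bobadilla-Koll\'ar}, J. Reine Angew. Math. 781 (2021).
\bibitem{luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and K-theory}, Springer, 2002.
\bibitem{maxim} L. Maxim, \emph{On singular generalizations of the Singer-Hopf conjecture}, Math. Nachr. 296 (2023).
\bibitem{mochizuki1} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I and II}, Mem. Amer. Math. Soc. 185 (2007).
\bibitem{mochizuki2} T. Mochizuki, \emph{$L^2$-complexes and twistor complexes of tame harmonic bundles}, arXiv:2204.10443.
\bibitem{nr} T. Napier and M. Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998).
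\bibitem{schnell} C. Schnell, \emph{Holonomic D-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015).
\bibitem{simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\end{thebibliography}
\end{document}
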